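\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\Real}{\mathbb R}

\title[Ricci flow with arbitrary cone angles]{Long time behavior of the Ricci flow on surfaces with arbitrary cone angles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the angle preserving normalized Ricci flow on a closed Riemann surface of any genus, with cone angles of any size. Every solution either converges to a metric of constant curvature or collapses, along subsequences, away from finitely many points. Let $2\pi a_*$ be the smallest angle on the surface. If the conical Euler number is less than $1+a_*$, a collapsing solution converges to an explicit bouquet of football solitons, and we determine which bouquets occur, apart from a case of equality. The constant $1$ cannot be increased, because there are shrinking solitons without rotational symmetry.
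\end{abstract}

\maketitle

\section{Introduction}

On a closed connected Riemann surface $S$, the normalized Ricci flow
\begin{equation}\label{flow}
\frac{\partial g}{\partial t}=(r-2K)g
\end{equation}
carries every smooth conformal metric to one of constant curvature. Here $K$ is the Gauss curvature and $r/2$ is its average. This is the theorem of Hamilton \cite{Ham} and Chow \cite{Chow}.

Our subject is the same flow for metrics with cone points. Let $\beta=\sum_{i=1}^N\beta_ip_i$ with $\beta_i>-1$. A metric in the conformal class $(S,\beta)$ has the form $e^{2u}\abs z^{2\beta_i}\abs{dz}^2$ near $p_i$, with $u$ bounded. Its angle at $p_i$ is $2\pi a_i$, where $a_i=1+\beta_i$. Put $a(p_i)=a_i$, put $a(q)=1$ at all other points, and set
\[
a_*=\min_{q\in S}a(q),\qquad \chi=\chi(S)+\sum_i\beta_i .
\]

The flow that preserves the angles was studied by Yin \cite{Y1}. The main theorem there is short time existence, with constant area and the Gauss--Bonnet formula. Yin also constructed solitons on the tear drop and the football, and asked whether the flow exists for all time and tends to a special metric. In \cite{Y2} he reported a gap in the first proof and, for more regular initial metrics, proved long time existence for all angles.

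Convergence is understood when every angle is less than $2\pi$. Mazzeo, Rubinstein and Sesum \cite{MRS} proved convergence to constant curvature under Troyanov's condition. Phong, Song, Sturm and Wang \cite{PSSW1,PSSW2} showed that when this condition fails the limit is a single soliton, which they identified. Ramos \cite{Ram} treated angles at most $\pi$. It is noted in \cite{MRS} that their convergence proof does not extend to angles larger than $2\pi$, and we know of no general description of the limits for such angles when $\chi>0$. The situation is different there, since $\chi$ can be positive in every genus.

Our first aim is an alternative that holds for every $(S,\beta)$. Either the conformal factor converges uniformly to that of a constant curvature metric, or the metric collapses, along subsequences, outside finite sets (Theorem \ref{thm_alt}). Collapse is impossible if $\chi<2a_*$. If $\chi>2a_*$ it does occur, except possibly for a discrete set of values $\chi\ge2$ (Theorem \ref{thm_exist}).

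The second and principal aim is to find the limit of a collapsing solution when
\begin{equation}\label{range}
\chi<1+a_* .
\end{equation}
This holds for every sphere with two or more cone points whose angles are all less than $2\pi$. It also allows any genus and arbitrarily large angles. We prove that the solution converges, without passing to subsequences, to a bouquet of football solitons (Theorem \ref{thm_main}). There is one football for each member of a set $Q$ of cone points with $2\sum_Qa_j\le\chi$. The rest of the surface, with all its topology, shrinks to the common point of the bouquet. The angles at that point are fixed by the total area and by the rule that all the footballs have the same curvature there. Every nonempty $Q$ with $2\sum_Qa_j<\chi$ occurs (Theorem \ref{thm_exist}).

Finally we show that the constant $1$ in \eqref{range} is optimal. There are spheres with two cone points, with both angles as close to $2\pi$ as we like, that carry shrinking solitons with a non-gradient vector field and no rotational symmetry (Theorem \ref{thm_nonsym}). We do not classify the limits of collapsing solutions when $\chi\ge1+a_*$.

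The alternative is proved with familiar tools. For the analogous flow with smooth data, Cast\'eras \cite{Cas} obtained convergence and divergence results, and Kavallaris and Suzuki \cite{KS} used the \L ojasiewicz--Simon inequality. The counting of concentration points follows Chen and Li \cite{CL} and Carlotto and Malchiodi \cite{CM}. For the main theorem we replace Perelman's entropy, used in \cite{PSSW1}, by Aleksandrov reflection. Reflection was applied to the Ricci flow on the smooth sphere by Bartz, Struwe and Ye \cite{BSY}, and our form of it resembles the one used for the porous medium equation in \cite{CVW}. The new point is that \eqref{range} lets us run it inside one coordinate disc. The Lyapunov functional in Section \ref{sec_sol} is the modified Ding functional of toric geometry; see \cite{BB}.

Section \ref{sec_basic} collects basic estimates and Section \ref{sec_alt} proves the alternative. Section \ref{sec_sol} describes the footballs and characterizes them among eternal solutions. Section \ref{sec_planes} contains the reflection argument and Section \ref{sec_limit} the main theorem. The last two sections construct collapsing solutions and solitons without symmetry.

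\section{Basic estimates}\label{sec_basic}

In this section we fix the class of solutions and record the estimates that hold for all of them.

Choose coordinate discs $D_i=\{\abs z<1\}$ around the $p_i$, with disjoint closures. Fix a metric $\tilde g$ in $(S,\beta)$ that is smooth away from the $p_i$ and equals $\abs z^{2\beta_i}\abs{dz}^2$ on $D_i$. We write $g=e^{2u}\tilde g$, so that \eqref{flow} reads $u_t=r/2-K$. In $D_i$ we also use cylindrical coordinates, $z=e^{s+i\theta}$.

\begin{defn}
The metric $e^{2u_0}\tilde g$ is \emph{admissible} if $u_0$ and its curvature $K_0$ have finite Dirichlet integral and lie in the weighted space $C^{2,\alpha}(S,\beta)$ of \cite{Y1}. The last condition means that they are $C^{2,\alpha}$ away from the $p_i$, and uniformly $C^{2,\alpha}$ in $(s,\theta)$ on each $D_i$.
\end{defn}

We use the following part of Theorems 1.1--1.3 and 4.1 of \cite{Y2}.

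\begin{thm}[Yin]\label{thm_yin}
For an admissible initial metric, \eqref{flow} has a solution on $[0,\infty)$, classical away from the $p_i$, such that:
\begin{enumerate}
\item on each interval $[0,T]$, the functions $u$ and $u_t$ are bounded and have bounded Dirichlet integral;
\item for each $t>0$, we have $u_s\to0$ and $u_\theta=O(e^s)$ in $D_i$ as $s\to-\infty$, uniformly in $\theta$.
\end{enumerate}
\end{thm}

Statement (2) is read off from the expansion in \cite[Theorem 1.3]{Y2}. From now on, a solution means one given by Theorem \ref{thm_yin}.

Lebesgue and Sobolev spaces refer to a fixed smooth conformal metric of area one, with area element $d\hat A$. Then $d\tilde A=h\,d\hat A$, where $h\in L^p$ for some $p>1$ and $\log h\in L^1$. Set
\[
\mu_t=\frac{dA}{2\pi},\qquad \kappa_t=\frac{K\,dA}{2\pi},\qquad \tilde\kappa=\frac{\tilde K\,d\tilde A}{2\pi},\qquad \Lambda(t)=-\int_Su\,d\hat A .
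\]
Points have zero capacity and $u\in H^1$. So, as measures on all of $S$,
\begin{equation}\label{meas}
-\triangle u=2\pi(\kappa_t-\tilde\kappa),\qquad \partial_t\mu_t=r\mu_t-2\kappa_t .
\end{equation}
In particular $\kappa_t(S)=\chi$ and the area is constant. When $\chi>0$ we may scale so that $r=2$, and then $\mu_t(S)=\chi$.

\begin{lem}\label{lem_max}
Let $\Omega\subset S$ be open. Let $f$ be bounded on $\overline\Omega\times[t_0,t_1]$ and continuous away from the $p_i$. Suppose that, away from the $p_i$, we have $f_t\le A\tilde\triangle f+Bf$ in $\Omega$, with $A>0$ and $B$ bounded, and $f\le0$ on the parabolic boundary. Then $f\le0$.
\end{lem}

\begin{proof}
We use a barrier as in \cite{Jef}. After multiplying $f$ by $e^{-Ct}$ we may assume $B\le0$. Take $\psi\le0$, smooth away from the $p_i$ and equal to $\log\abs z$ near them. Then $\tilde\triangle\psi$ is bounded. For large $C$, the function $f+\varepsilon(\psi-C(t-t_0))$ has no positive maximum, and it tends to $-\infty$ at the $p_i$. Let $\varepsilon\to0$.
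\end{proof}

If $g_1=e^{2f}g_2$ and both metrics solve \eqref{flow} with the same $r$, then
\begin{equation}\label{diff}
f_t=\triangle_{g_2}f+K_1(e^{2f}-1).
\end{equation}
Comparing $\pm f$ with a solution of $y'=C(e^{2y}-1)$ shows that a solution with $u$ and $u_t$ bounded on finite time intervals is unique. It also shows that $u(t)$ depends continuously on $u_0$ in the uniform norm.

Applied to $K_t=\triangle_gK+K(2K-r)$, Lemma \ref{lem_max} gives
\begin{equation}\label{lower}
K\ge-C_0\quad\text{for all }t,\qquad K\ge-Ce^{-2t}\quad\text{if }r=2 .
\end{equation}
It also shows that $K\ge0$ is preserved.

Next consider the Liouville energy
\[
F(u)=\frac12\int_S\abs{\nabla u}^2+\int_S\tilde Ku\,d\tilde A .
\]
Since $t\mapsto u(t)$ is locally Lipschitz into $H^1$, equation \eqref{meas} gives
\begin{equation}\label{energy}
\frac{d}{dt}F(u)=\int_SKu_t\,dA=-\int_Su_t^2\,dA\quad\text{for a.e. }t.
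\end{equation}
With a Green function $0\le G=-\log\operatorname{dist}+O(1)$ we have
\begin{equation}\label{green}
u(x)+\Lambda=\int_SG(x,y)\,d(\kappa_t-\tilde\kappa)(y).
\end{equation}
By \eqref{lower} the total variation of $\kappa_t$ is bounded. Hence
\begin{equation}\label{FL}
\norm{u+\Lambda}_{L^2}\le C,\qquad F(u)=\frac12\int_S\abs{\nabla u}^2-2\pi\chi\Lambda+O(1).
\end{equation}
The constants here depend only on $C_0$, the area and the background. Also $\Lambda\ge-C$, by Jensen's inequality.

\section{Convergence and collapse}\label{sec_alt}

Here $(S,\beta)$ is arbitrary. We show that the behavior of a solution is decided by $\Lambda$.

\begin{prop}\label{prop_conv}
If $\Lambda(t)$ does not tend to $+\infty$, then $u(t)$ converges in $H^1$ and uniformly to a continuous function $u_\infty$, and $e^{2u_\infty}\tilde g$ has curvature $r/2$.
\end{prop}

\begin{proof}
Since $u_t\le C$, the function $\Lambda$ is bounded on a sequence of unit intervals going to infinity. By \eqref{energy} and \eqref{FL}, $F$ is bounded below along the flow, and $u$ is bounded in $H^1$ on these intervals. So there are $t_n\to\infty$ with $\int u_t^2\,dA\to0$ at $t_n$ and $u(t_n)\rightharpoonup u_\infty$ in $H^1$.

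Put $J(u)=F(u)-\frac r4\int e^{2u}d\tilde A$. Along the flow $J-F$ is constant and $J'(u)=-u_t\,dA$. Fix $p'\in(1,p)$. By Trudinger's inequality, $J$ is analytic on $H^1$, and $u\mapsto he^{2u}$ takes weakly convergent sequences in $H^1$ to strongly convergent ones in $L^{p'}\subset H^{-1}$. In particular
\[
\norm{J'(u)}_{H^{-1}}\le C\norm{u_t}_{L^2(dA)}
\]
as long as $u$ stays in a bounded set of $H^1$. It follows that $J'(u_\infty)=0$ and that $u(t_n)\to u_\infty$ strongly. Also $J(u(t))$ decreases to $J(u_\infty)$.

The Hessian $J''(u_\infty):H^1\to H^{-1}$ is Fredholm of index zero. The \L ojasiewicz--Simon inequality (\cite{Sim}, in the form of \cite[Theorem 1]{FM}) therefore gives $\vartheta\in(0,\frac12]$ and a closed ball $\mathcal U\subset H^1$ around $u_\infty$ on which
\[
\abs{J(u)-J(u_\infty)}^{1-\vartheta}\le C\norm{J'(u)}_{H^{-1}} .
\]
Suppose that $u(t)\in\mathcal U$ for $t\in[t_n,t_n']$. Then \eqref{energy} gives
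\[
\norm{e^{u(t_n')}-e^{u(t_n)}}_{L^2(d\tilde A)}\le\int_{t_n}^{t_n'}\norm{u_t}_{L^2(dA)}dt\le C\big(J(u(t_n))-J(u_\infty)\big)^\vartheta\to0 .
\]
So $u(t_n')\rightharpoonup u_\infty$. The convergence is strong, because $J(u(t_n'))\to J(u_\infty)$ and $J-\frac12\int\abs{\nabla u}^2$ is sequentially weakly continuous. Taking $t_n'$ to be a first exit time, we see that $u$ eventually stays in $\mathcal U$. Taking $t_n'\ge t_n$ arbitrary, we get $u(t)\to u_\infty$ in $H^1$.

Fix $\tau>0$ and let $U=\frac1\tau\int_t^{t+\tau}u$. By \eqref{meas},
\[
-\frac{\triangle U}{2\pi}=\frac r{2\tau}\int_t^{t+\tau}\mu_{t'}\,dt'-\frac{\mu_{t+\tau}-\mu_t}{2\tau}-\tilde\kappa .
\]
The right side converges in $L^{p'}$ as $t\to\infty$, so $U\to u_\infty$ in $W^{2,p'}\subset C^0$. Finally $u(t+\tau)-C\tau\le U\le u(t)+C\tau$, and $\tau$ is arbitrary.
\end{proof}

The next proposition is stated for sequences of solutions, as needed in Section \ref{sec_exist}. Its proof also applies to the stationary solutions $u_\infty$ above.

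\begin{prop}\label{prop_coll}
Let $u_n$ be solutions on $[0,2]$ with the same area and with $K\ge-C_0$. Suppose that at time $0$ we have $F(u_n)\le C$ and $\Lambda_n\to\infty$, and that the measures $dA_n/2\pi$ converge weakly to $\mu$. Then:
\begin{enumerate}
\item $\mu$ has finite support, and $2\sum_{q\in\operatorname{supp}\mu}\min\{1,a(q)\}\le\chi$;
\item $u_n(\cdot,2)\to-\infty$ locally uniformly on $\{q:\mu(\{q\})<\eta_0\}$, where $\eta_0>0$ depends only on $(S,\beta)$, $r$ and $C_0$.
\end{enumerate}
\end{prop}

\begin{proof}
We drop the index $n$.

(1) On a small disc $D$ around $q$, the Moser--Trudinger--Troyanov inequality (see \cite{Tro,CM}) says that
\[
\log\int_De^{2\xi}d\tilde A\le\frac1{4\pi\min\{1,a(q)\}}\int_D\abs{\nabla\xi}^2+C,\qquad \xi\in H_0^1(D).
\]
Take distinct points $q_1,\dots,q_l\in\operatorname{supp}\mu$, and cutoff functions $\psi_j$ with disjoint supports and $\psi_j=1$ near $q_j$. For $\xi=\psi_j(u+\Lambda)$ the left side is at least $2\Lambda-C$. Summing and using \eqref{FL}, we get
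\[
8\pi\Lambda\sum_j\min\{1,a(q_j)\}\le(1+\varepsilon)\int_S\abs{\nabla u}^2+C_\varepsilon\le(1+\varepsilon)4\pi\chi\Lambda+C_\varepsilon' .
\]
Let $n\to\infty$ and then $\varepsilon\to0$.

(2) For $\tau=0,1$, let $U_\tau=\int_\tau^{\tau+1}u\,dt$ and let $\lambda_\tau$ be its mean. Since $u_t\le C$, we have $u(\tau+1)\le U_\tau+C$ and $\lambda_\tau\to-\infty$. For the same reason $\mu_t\le C\mu_\tau$ for $t\in[\tau,2]$. By \eqref{meas}, $-\triangle U_\tau=2\pi(\nu_\tau-\tilde\kappa)$, where
\[
\nu_\tau=\frac r2\int_\tau^{\tau+1}\mu_t\,dt-\frac{\mu_{\tau+1}-\mu_\tau}2,\qquad \abs{\nu_\tau}\le C'\mu_\tau ,
\]
and $C'$ depends only on $r$ and $C_0$. Choose $l$ with $1/l+1/p<1$, and $\eta_0$ with $lC'\eta_0<1$.

If $\mu(\{q\})<\eta_0$, then $\abs{\nu_0}(D)\le C'\eta_0$ for a disc $D$ around $q$ and all large $n$. Jensen's inequality in the Green representation, as in Brezis and Merle \cite{BM}, bounds $e^{2(U_0-\lambda_0)}$ in $L^l_{loc}(D)$. So the densities of $\mu_1$ and $\nu_1$ are bounded in $L^{p'}_{loc}(D)$ for some $p'>1$. Then $U_1-\lambda_1$ is locally bounded in $D$, and $u(2)\le\lambda_1+C\to-\infty$ near $q$.
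\end{proof}

We call a solution \emph{collapsing} if $\Lambda(t)\to\infty$. Applying Proposition \ref{prop_coll} on the intervals $[t_n-2,t_n]$, we arrive at the first result.

\begin{thm}\label{thm_alt}
For any $(S,\beta)$ and any admissible initial metric, exactly one of the following holds.
\begin{enumerate}
\item[(A)] $u(t)$ converges uniformly, and the limit metric has constant curvature and the same cone angles.
\item[(B)] The solution is collapsing. Every sequence $t_n\to\infty$ has a subsequence along which $u(t_n)\to-\infty$ locally uniformly outside a nonempty finite set $Q$ with
\[
2\sum_{q\in Q}\min\{1,a(q)\}\le\chi .
\]
\end{enumerate}
In particular, {\rm(A)} always holds when $\chi<2a_*$.
\end{thm}

In the rest of the paper $\chi>0$ and $r=2$.

\section{Footballs and bouquets}\label{sec_sol}

This section introduces the limit spaces and proves a rigidity statement for them. For $g=e^{2v}(ds^2+d\theta^2)$ the flow is
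\begin{equation}\label{cyl}
v_t=e^{-2v}(v_{ss}+v_{\theta\theta})+1 .
\end{equation}

We first write the solitons of \cite{Ham,Y1} in a convenient form. Given $a,b>0$, define $c=c(a,b)$ by
\[
\int_{-a}^bye^{-cy}dy=0 .
\]
The mean of the probability density proportional to $e^{-cy}$ on $[-a,b]$ decreases strictly from $b$ to $-a$ as $c$ runs through $\Real$. It increases with $b$ and decreases with $a$. So $c(a,b)$ is well defined and smooth, strictly increasing in $b$ and strictly decreasing in $a$. Also $c(a,a)=0$.

Let $\phi$ solve
\begin{equation}\label{phi}
\phi'(x)=c\phi-2x,\qquad\phi(-a)=0 .
\end{equation}
Then $\phi>0$ on $(-a,b)$ and $\phi(b)=0$. Define $x(s)$ and $V(s)=V_{a,b}(s)$ by $x'=\phi(x)=e^{2V}$ and $x(0)=0$. We have $2V'=\phi'(x)$, so $V'$ tends exponentially to $a$ at $-\infty$ and to $-b$ at $+\infty$. Differentiating once more gives $K=1-cV'$. Thus $V(s+ct)$ solves \eqref{cyl}.

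We denote by $\Sigma(a,b)$ the sphere with the metric $e^{2V}(ds^2+d\theta^2)$. Its tips at $s=-\infty$ and $s=+\infty$ have angles $2\pi a$ and $2\pi b$, and its area is $2\pi(a+b)$. The curvature at the second tip is $1+b\,c(a,b)$. By scaling, $b\,c(a,b)=c(a/b,1)$. This quantity is strictly increasing in $b$, vanishes at $b=a$, and tends to infinity with $b$. So the following definition makes sense.

\begin{defn}\label{defn_bouquet}
Let $Q$ be a nonempty set of cone points with $2\sum_Qa_j\le\chi$. Let $b_j^*\ge a_j$ be the unique numbers such that
\[
\sum_Q(a_j+b_j^*)=\chi\qquad\text{and}\qquad b_j^*\,c(a_j,b_j^*)\ \text{does not depend on }j .
\]
The \emph{bouquet} $\mathcal B(Q)$ is the length space obtained from the $\Sigma(a_j,b^*_j)$ by identifying their second tips.
\end{defn}

\begin{prop}\label{prop_rigid}
Let $v(s,t)$ be smooth on $\Real^2$ and put $x=-a+\int_{-\infty}^se^{2v}$. Suppose that $x(+\infty,t)=b$ for all $t$, where $a,b>0$, and that $x_t=2(x+v_s)$. Let $\sigma(t)$ be the zero of $x(\cdot,t)$. Suppose also that for all $s$ and $t$,
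\begin{equation}\label{tight}
\abs{v_s}\le C,\qquad v(\sigma(t),t)\ge-C,\qquad v(s,t)\le C-\abs{s-\sigma(t)}/C .
\end{equation}
Then $v=V_{a,b}(s-\sigma(t))$ and $\sigma'=-c(a,b)$.
\end{prop}

\begin{proof}
Let $c=c(a,b)$, and let $w(y)$ be the probability density on $[-a,b]$ proportional to $e^{-cy}$. Put $\varphi=\int_{\sigma(t)}^sx$, let $\varphi^*(y)=\sup_s(ys-\varphi)$, and set
\[
\mathcal D=-\frac12\log\int_\Real e^{-2\varphi}ds+\int_{-a}^b\varphi^*w\,dy .
\]
As $w$ has mean zero, $\mathcal D$ is invariant under translations in $s$. By \eqref{tight}, the profiles $v(\cdot+\sigma(t),t)$ are precompact for locally uniform convergence. For these profiles $\varphi-\max\{-as,bs\}$ is uniformly bounded, and it converges uniformly on $\Real$ when the profiles converge. So $\mathcal D$ is bounded and continuous on the closure of the set of profiles.

Consider the probability densities $\nu=e^{-2\varphi}/\int e^{-2\varphi}$ and $\omega=w(x)e^{2v}$. Both give $x$ mean zero. Up to functions of $t$ alone, we have $\varphi_t=2\varphi+2v=\log(\omega/\nu)+cx$. Also $\varphi^*_t(x(s))=-\varphi_t(s)$. Hence
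\[
\frac{d\mathcal D}{dt}=\int_\Real\varphi_t(\nu-\omega)\,ds=-\int_\Real(\omega-\nu)\log\frac\omega\nu\,ds\le0 .
\]
The differentiation is allowed since $\varphi_t$ grows at most linearly, while $\nu$ and $\omega$ decay exponentially.

If $\omega=\nu$ for a profile in the closure, then $2v+2\varphi-cx$ is constant. So $2v_s=ce^{2v}-2x$, the function $e^{2v}$ of $x$ solves \eqref{phi}, and the profile is $V_{a,b}$.

Since $\mathcal D$ is bounded, its derivative tends to zero along a sequence $t\to+\infty$ and along a sequence $t\to-\infty$. By Fatou's lemma, the profiles tend to $V_{a,b}$ along both. So $\mathcal D$ has equal limits at $\pm\infty$ and is constant. Therefore $\omega=\nu$ for all $t$. Finally $-\sigma'e^{2v}=x_t=2(x+v_s)=ce^{2v}$.
\end{proof}

\section{Moving planes}\label{sec_planes}

We now assume $\chi<1+a_*$ and prove that the solution is nearly rotationally symmetric near each cone point, uniformly in time.

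Fix $\chi'$ with $\chi<\chi'<1+a_*$. By \eqref{lower} we have $u\le t+C$, so the negative part of $\kappa_t$ is at most $C\,d\tilde A$. Its mass is $O(e^{-2t})$. Hence there is $t_0>0$ after which the positive part has mass at most $\chi'$. For $t\ge t_0$, formula \eqref{green} gives
\begin{equation}\label{circle}
u\ge-\Lambda-C,\qquad \frac1{2\pi}\int_0^{2\pi}u(z_0+\rho e^{i\alpha})\,d\alpha\le-\Lambda+\chi'\log\frac1\rho+C ,
\end{equation}
the second inequality holding for every circle in a disc $D_i$.

Fix a cone point, of angle $2\pi a$, and put $\zeta=1/z$. On $\abs\zeta\ge1$ the metric is $e^{2W}\abs{d\zeta}^2$, where
\[
W=u-(1+a)\log\abs\zeta .
\]

\begin{lem}\label{lem_reflect}
There is $L_0\ge2$ such that, for all $t\ge t_0$,
\begin{equation}\label{two}
W(\zeta,t)\le W(\zeta',t)\quad\text{if}\quad\abs{\zeta'}\ge1\quad\text{and}\quad\abs\zeta^2-\abs{\zeta'}^2\ge2L_0\abs{\zeta-\zeta'} .
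\end{equation}
\end{lem}

\begin{proof}
For $\zeta\ne\zeta'$, the last condition says that $\zeta$ is the mirror image of $\zeta'$ in a line at distance at least $L_0$ from $0$, with $\zeta'$ on the same side as $0$. Write $R=\abs\zeta$ and $R'=\abs{\zeta'}$. The condition implies $R>R'$ and $R+R'\ge2L_0$.

\emph{Step 1: \eqref{two} holds at $t_0$ for all large $L_0$.} By Theorem \ref{thm_yin}(2), there is $R_1$ such that $RW_R\le-1$ and $\abs{W_\theta}\le C/R$ for $R\ge R_1$. If $R'\le R_1$, then $R\ge2L_0-R_1$, and the claim follows from $W\to-\infty$ at infinity. If $R'\ge R_1$, go from $\zeta'$ to $\zeta$ first along a ray and then along the circle of radius $R$. The angle traversed is at most $\pi\abs{\zeta-\zeta'}/R$, and $\log(R/R')\ge(R^2-R'^2)/(2R^2)$. So for large $L_0$,
\[
W(\zeta)-W(\zeta')\le-\log\frac R{R'}+\frac{C\abs{\zeta-\zeta'}}{R^2}\le(C-L_0)\frac{\abs{\zeta-\zeta'}}{R^2}\le0 .
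\]

\emph{Step 2: if $L_0$ is large and \eqref{two} holds at a time $t\ge t_0$, then at that time}
\begin{equation}\label{gap}
\sup_{\abs\zeta\ge2L_0-1}W\le\inf_{\abs\zeta=1}W-1 .
\end{equation}
Let $R\ge2L_0-1$ and $\zeta'=\zeta/w$ with $\abs{w-2}=1/100$. Then
\[
\frac{R^2-R'^2}{\abs{\zeta-\zeta'}}=R\,\frac{\abs w-\abs w^{-1}}{\abs{w-1}}\ge\frac75R\ge2L_0 ,
\]
so $W(\zeta)\le W(\zeta')$. As $w$ varies, $1/\zeta'$ describes a circle of radius $1/(100R)$. Averaging over it and using \eqref{circle}, we find
\[
W(\zeta)\le-\Lambda+C-(1+a-\chi')\log R .
\]
On the unit circle $W\ge-\Lambda-C$. These constants do not depend on $L_0$ or $t$, and $1+a>\chi'$. This proves \eqref{gap}.

\emph{Step 3.} Fix $L_0$ as in both steps, and suppose that \eqref{two} holds at time $T$. Since $W_t=u_t$ is bounded on finite time intervals, \eqref{gap} without the $-1$ holds on some interval $[T,T+\tau]$.

Take a line at distance $L\ge L_0$ from $0$, and denote reflection in it by $\zeta\mapsto\zeta^*$. Let $\Omega$ be the part of $\{\abs\zeta>1\}$ on the same side as $0$, and put $f(\zeta)=W(\zeta^*)-W(\zeta)$ on $\Omega$. This function is bounded, because $\abs\zeta\le\abs{\zeta^*}\le\abs\zeta+2L$. It satisfies \eqref{diff} with bounded $K_1$. It vanishes on the line and is nonpositive at time $T$. It is also nonpositive on the unit circle, where $\abs{\zeta^*}\ge2L_0-1$.

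By Lemma \ref{lem_max}, $f\le0$ on $[T,T+\tau]$. So \eqref{two} holds on this interval. As \eqref{two} is a closed condition on $t$, it holds for all $t\ge t_0$.
\end{proof}

In cylindrical coordinates the conformal factor is $v=u+as$. A bar will denote the average over $\theta$.

\begin{prop}\label{prop_sym}
There is $s_0<0$ such that $\abs{v-\bar v}\le Ce^s$ for all $s\le s_0$ and $t\ge t_0$.
\end{prop}

\begin{proof}
The condition in \eqref{two} holds whenever $R\ge R'+2L_0$. Hence
\[
\overline W(R+2L_0)\le W(Re^{i\theta})\le\overline W(R-2L_0)\qquad\text{for }R\ge4L_0 .
\]
Moreover $\abs{R\,\overline W_R}\le C$, since the total variation of $\kappa_t$ is bounded. So $W$ oscillates by at most $C/R$ on the circle of radius $R=e^{-s}$.
\end{proof}

\section{Limits of collapsing solutions}\label{sec_limit}

In this section $\chi<1+a_*$ and the solution is collapsing. We first decide which cone points keep area. We then show that a football forms at each of them, and finally we find its second angle.

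Since $\chi<2$, Proposition \ref{prop_coll}(1) shows that every weak limit of $\mu_t$ is supported on cone points with $a_i<1$. Work at a cone point of angle $2\pi a$, and shift $s$ so that $s_0=0$. Let $m(s,t)$ and $k(s,t)$ be the masses of $\mu_t$ and $\kappa_t$ on $(-\infty,s)\times S^1$, and let $M(t)=m(0,t)$. The sum of the $M(t)$ over all cone points tends to $\chi$.

By \eqref{meas}, \eqref{green} and Proposition \ref{prop_sym}, for $s\le0$ we have
\begin{equation}\label{oneD}
\bar v_s=a-k,\quad m_t=2(m-k),\quad e^{2\bar v}\le m_s\le Ce^{2\bar v},\quad\bar v(0,t)=-\Lambda+O(1).
\end{equation}
By \eqref{lower}, $\bar v$ is Lipschitz and almost concave:
\begin{equation}\label{concave}
\abs{\bar v_s}\le C,\qquad\bar v_s(s',t)\le\bar v_s(s,t)+Ce^{-2t}\quad\text{for }s<s' .
\end{equation}

\begin{lem}\label{lem_mass}
There is $\delta\in(0,a/3]$ such that either $M(t)\to0$, or $M(t)\ge a+3\delta$ for all large $t$.
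\end{lem}

\begin{proof}
For large $t$, \eqref{FL} gives $\int_{-\infty}^0\bar u_s^2\,ds\le C\Lambda$. Therefore
\[
\bar v(s,t)\le-\Lambda+C-a\abs s+\sqrt{C\Lambda\abs s} .
\]
So $m(-C_1\Lambda,t)\to0$ for a suitable constant $C_1$. Put $\delta=\min\{a/3,1/(10C_1)\}$.

Let $\eta>0$, and suppose that $M(t)\ge\eta$ with $t$ large depending on $\eta$. At some $s\in[-C_1\Lambda,0]$ we have $e^{2\bar v}\ge\eta/(C\Lambda)$, and hence $\bar v(s,t)-\bar v(0,t)\ge\Lambda/2$. So $\bar v_s\le-1/(2C_1)$ somewhere, and \eqref{concave} gives $k(0,t)\ge a+4\delta$.

Thus $M'\le-2\delta$ whenever $\eta\le M\le a+3\delta$ and $t$ is large. If $M<a+3\delta$ at arbitrarily large times, it follows that $\limsup M\le\eta$ for every $\eta$.
\end{proof}

Let $Q$ be the set of cone points where the second case holds. It is the support of every weak limit of $\mu_t$. By Proposition \ref{prop_coll},
\begin{equation}\label{Q}
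Q\ne\emptyset,\qquad2\sum_Qa_j\le\chi,\qquad u\to-\infty\ \text{locally uniformly on }S\setminus Q .
\end{equation}
At a point of $Q$, define $\sigma(t)$ for large $t$ by $m(\sigma(t),t)=a$. The next lemma rules out long thin cylinders.

\begin{lem}\label{lem_tight}
At a point of $Q$, for all large $t$ and all $s\le0$,
\begin{equation}\label{bounds}
\abs{\bar v(\sigma(t),t)}\le C,\qquad\bar v(s,t)\le C-\abs{s-\sigma(t)}/C,\qquad\abs{\sigma'(t)}\le C .
\end{equation}
\end{lem}

\begin{proof}
We first claim that for each $A$ and all large $t$,
\begin{equation}\label{tail}
\bar v(s_1,t)\ge-A\quad\text{implies}\quad\bar v(s,t)\le C_A-\abs{s-s_1}/C_A\ \text{ for }s\le0.
\end{equation}
Indeed, $\bar v$ is Lipschitz and $\int e^{2\bar v}ds\le\chi$. So $\bar v\le C$, and every interval of a certain length $l=l(A)$ contains a point where $\bar v\le-A-1$. Hence $\bar v_s\ge1/l$ somewhere in $[s_1-l,s_1]$. By \eqref{concave}, $\bar v_s\ge1/(2l)$ on $(-\infty,s_1-l]$. In the same way $\bar v_s\le-1/(2l)$ on $[s_1+l,0]$, if this interval is not empty. This proves \eqref{tail}.

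Define $\sigma_\pm(t)$ by $m(\sigma_\pm,t)=a\pm\delta$. The intervals $(-\infty,\sigma_-]$ and $[\sigma_+,0]$ each carry mass at least $2\delta$. By \eqref{oneD},
\[
\sigma_-'=\frac{2(\delta-\bar v_s)}{m_s}\Big|_{\sigma_-},\qquad\sigma_+'=-\frac{2(\delta+\bar v_s)}{m_s}\Big|_{\sigma_+} .
\]
Suppose that $(\sigma_+-\sigma_-)'>0$ at a large time. Then $\bar v_s(\sigma_-)>\delta$ or $\bar v_s(\sigma_+)<-\delta$. In the first case $\bar v_s\ge\delta/2$ to the left of $\sigma_-$, so $2\delta\le Ce^{2\bar v(\sigma_-)}/\delta$. In the second case we get $2\delta\le Ce^{2\bar v(\sigma_+)}/\delta$ in the same way.

In both cases \eqref{tail} applies with a fixed $A$. All but $\delta$ of the mass then lies in an interval of bounded length, which must contain $\sigma_\pm$. So $\sigma_+-\sigma_-$ can increase only while it is below a fixed constant, and hence it is bounded.

It follows that $m_s\ge1/C$ somewhere in $[\sigma_-,\sigma_+]$. Then $\bar v(\sigma)\ge-C$ by the Lipschitz bound. The remaining assertions follow from \eqref{tail} and $\sigma'=-2\bar v_s/m_s$.
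\end{proof}

For $p_j\in Q$ put $d_j=-\sigma_j$ and $b_j=M_j-a_j$. The $b_j(t)$ stay in a compact subset of $(0,\infty)$, and their sum tends to $B=\chi-\sum_Qa_j$. Comparing $\bar v$ at $\sigma_j$ and at $0$ gives $\Lambda\le Cd_j+C$. Hence $d_j\to\infty$, while $d_j\le Ct$ by \eqref{bounds}. Set
\[
\hat\Lambda(t)=\int_0^\infty2e^{-2\tau}\Lambda(t+\tau)\,d\tau .
\]

\begin{lem}\label{lem_balance}
We have $b_jd_j=\hat\Lambda+O(1)$. Consequently
\begin{equation}\label{bhat}
b_j=\hat b_j+o(1),\qquad\text{where}\quad\hat b_j=\frac{B\,d_j^{-1}}{\sum_Qd_i^{-1}} .
\end{equation}
\end{lem}

\begin{proof}
Fix a large $t$ and let $d=d_j(t)$. The function $I(\tau)=\int_{-d}^0(m(s,t+\tau)-a_j)\,ds$ is bounded for $\tau\ge0$. By \eqref{oneD}, \eqref{concave} and \eqref{bounds},
\[
I-\tfrac12I'=\bar v(-d,t+\tau)-\bar v(0,t+\tau)=\Lambda(t+\tau)+O(1+\tau).
\]
Multiplying by $2e^{-2\tau}$ and integrating gives $I(0)=\hat\Lambda(t)+O(1)$. On the other hand, the exponential decay in \eqref{bounds} gives $I(0)=b_jd+O(1)$. So $b_j=\hat\Lambda/d_j+o(1)$, and summing over $Q$ gives \eqref{bhat}.
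\end{proof}

\begin{lem}\label{lem_profile}
If $t_n\to\infty$ and $b_j(t_n)\to b$, then $v(s+\sigma_j(t_n),\theta,t_n)\to V_{a_j,b}(s)$ in $C^\infty_{loc}(\Real\times S^1)$. Moreover,
\begin{equation}\label{speed}
d_j(t+1)-d_j(t)=c(a_j,b_j(t))+o(1).
\end{equation}
\end{lem}

\begin{proof}
The functions $v(s+\sigma_j(t_n),\theta,t_n+t)$ solve \eqref{cyl} on domains that exhaust $\Real\times S^1\times\Real$. They are locally uniformly bounded, by Proposition \ref{prop_sym}, \eqref{concave} and \eqref{bounds}. By the Krylov--Safonov and Schauder estimates, a subsequence converges smoothly. The limit is independent of $\theta$, by Proposition \ref{prop_sym} and $\sigma_j\to-\infty$.

The $d_i$ are Lipschitz and tend to infinity. So \eqref{bhat} gives $b_j(t_n+t)\to b$ for every fixed $t$. By \eqref{bounds} no mass is lost in the limit. Hence $m-a_j$ tends to the function $x$ of Proposition \ref{prop_rigid}, with $x(+\infty,t)=b$. Equation \eqref{oneD} becomes $x_t=2(x+v_s)$, and \eqref{tight} holds. Proposition \ref{prop_rigid} identifies the limit and its speed. This applies to every sequence $t_n$ along which $b_j$ converges, so both assertions follow.
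\end{proof}

\begin{lem}\label{lem_angles}
As $t\to\infty$, $b_j(t)$ tends to the number $b_j^*$ of Definition \ref{defn_bouquet}.
\end{lem}

\begin{proof}
Put $H_j(b)=b\,c(a_j,b)$, $y_j=\log(b_j^*d_j)$ and $Y=\max_Qy_j-\min_Qy_j$. By \eqref{speed} and Lemma \ref{lem_balance}, at integer times $n$,
\[
y_j(n+1)-y_j(n)=\frac{H_j(\hat b_j(n+1))+o(1)}{\hat\Lambda(n)} .
\]

Fix $\eta>0$ and suppose that $Y(n+1)=y_i(n+1)-y_j(n+1)\ge\eta$. The ratios $\hat b_l/b_l^*$ are proportional to $e^{-y_l}$, and $\sum\hat b_l=\sum b_l^*$. So at time $n+1$ we have
\[
\hat b_i/b_i^*\le1\le\hat b_j/b_j^*,\qquad \hat b_j/b_j^*\ge e^\eta\,\hat b_i/b_i^* .
\]
The $H_l$ are strictly increasing and $H_i(b_i^*)=H_j(b_j^*)$. Hence $H_i(\hat b_i)-H_j(\hat b_j)$ is at most a negative constant depending only on $\eta$.

Since $\hat\Lambda(n)\le Cn$, there is $\gamma>0$ such that, for all large $n$,
\[
Y(n+1)\le\max\{\eta,\ Y(n)-\gamma/n\} .
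\]
The harmonic series diverges, so $\limsup Y(n)\le\eta$. Thus $Y(n)\to0$. Since $y_j'\to0$, also $Y(t)\to0$, and \eqref{bhat} gives the lemma.
\end{proof}

We are ready for the main theorem.

\begin{thm}\label{thm_main}
Let $S$ have any genus, let $0<\chi<1+a_*$, and start \eqref{flow} from an admissible metric of area $2\pi\chi$. Then either $u(t)$ converges uniformly to the conformal factor of a metric of curvature $1$, or there is a nonempty set $Q$ of cone points, with $2\sum_Qa_j\le\chi$, for which the following hold as $t\to\infty$.
\begin{enumerate}
\item $u(t)\to-\infty$ locally uniformly on $S\setminus Q$, and $\mu_t\rightharpoonup\sum_Q(a_j+b_j^*)\delta_{p_j}$.
\item For $p_j\in Q$ there are $\sigma_j(t)\to-\infty$, with $\sigma_j(t)/t\to-c(a_j,b_j^*)$, such that the pullback of $g(t)$ by $z\mapsto e^{\sigma_j(t)}z$ converges to $\Sigma(a_j,b_j^*)$ in $C^\infty_{loc}(\mathbb C\setminus\{0\})$.
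\item $(S,g(t))$ converges to $\mathcal B(Q)$ in the Gromov--Hausdorff sense.
\end{enumerate}
\end{thm}

\begin{proof}
By Theorem \ref{thm_alt} we may assume that the solution is collapsing. Statements (1) and (2) follow from \eqref{Q} and Lemmas \ref{lem_profile} and \ref{lem_angles}.

For (3), fix a large $l$. The cylinders $\{\abs{s-\sigma_j}\le l\}$ converge smoothly to the corresponding parts of the footballs. By \eqref{bounds} and Proposition \ref{prop_sym}, the caps $\{s\le\sigma_j-l\}$ and the necks $\{\sigma_j+l\le s\le0\}$ have intrinsic diameter at most $Ce^{-l/C}$. What remains is a fixed compact connected subsurface of $S\setminus Q$ that meets every neck. Its diameter tends to zero by (1). Let $t\to\infty$ and then $l\to\infty$.
\end{proof}

\begin{rem}
On a sphere with at least three cone points, all of angle less than $2\pi$, at most one point satisfies $2a_j\le\chi$. The only possible bouquet is then $\Sigma(a_*,\chi-a_*)$, which is the limit found in \cite{PSSW1,PSSW2}.
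\end{rem}

\section{Existence of collapsing solutions}\label{sec_exist}

We now show that collapse takes place and that the bouquets are attained. We begin with a family of initial metrics of low energy.

Let $Q$ be a nonempty set of cone points with $2\sum_Qa_j<\chi$. A regular point may be included by treating it as a cone point with $a_j=1$. Choose $b_j>a_j$ with $\sum_Q(a_j+b_j)=\chi$. Let $\varrho_{j,d}$ be a smooth radial probability measure supported in $\{e^{-d-1}<\abs z<e^{-d}\}\subset D_j$, obtained by dilating a fixed one. For large $E$, and for $\tau$ in the simplex $\{\tau_j\ge0,\ \sum_Q\tau_j=1\}$, put
\[
d_j=\frac{E+\log(\tau_j+1/E)}{b_j} .
\]
Define $u_0$ by
\[
-\triangle u_0=2\pi\Big(\sum_Q(a_j+b_j)\varrho_{j,d_j}-\tilde\kappa\Big),\qquad\mu_0(S)=\chi .
\]

\begin{lem}\label{lem_test}
These metrics are admissible, have $K\ge0$, and depend continuously on $\tau$. As $E\to\infty$, we have $F(u_0)\to-\infty$ uniformly in $\tau$. Moreover $\mu_0(D_i)\le C/E^2$ if $p_i\notin Q$ or $\tau_i=0$.
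\end{lem}

\begin{proof}
The function $u_0$ is smooth on $S$ and harmonic near the cone points, and its curvature measure is nonnegative by construction. This gives the first assertions. By \eqref{green}, $u_0+\Lambda$ equals $(a_j+b_j)\min\{\log(1/\abs z),d_j\}+O(1)$ on $D_j$ for $p_j\in Q$, and it is $O(1)$ elsewhere. So $\mu_0(D_j)$ is comparable to $e^{2E-2\Lambda}(\tau_j+1/E)^2$, and the remaining mass is $O(e^{-2\Lambda})$. Hence $\Lambda=E+O(1)$, and the mass bound follows. Finally, \eqref{FL} and an integration by parts give
\[
F(u_0)=\pi\sum_Q(a_j+b_j)^2d_j-2\pi\chi E+O(1)\le\pi E\sum_Q\frac{a_j^2-b_j^2}{b_j}+O(1).\qedhere
\]
\end{proof}

Let $\eta_0$ be the constant of Proposition \ref{prop_coll} for $r=2$ and $C_0=0$. In the next proposition we fix $0<\eta<\min\{\eta_0,a_*,\chi/N\}$.

\begin{prop}\label{prop_kkm}
Suppose that $2\sum_Qa_j<\chi<2$. There is a collapsing solution such that, at all even integer times, $\mu_t(D_i)\ge\eta$ for $p_i\in Q$ and $\mu_t(D_i)<\eta$ for $p_i\notin Q$.
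\end{prop}

\begin{proof}
There is a number $F_0$ such that every solution with $K\ge0$ and $F(u(t))\le F_0$ has the following two properties:
\begin{enumerate}
\item[(a)] $\mu_t(D_i)\ge\eta$ for some $i$;
\item[(b)] if $\mu_t(D_i)<\eta$, then $\mu_{t+2}(D_i)<\eta$.
\end{enumerate}
To see this, take a sequence of counterexamples with $F\to-\infty$. Then $\Lambda\to\infty$ by \eqref{FL}. Since $\chi<2$, Proposition \ref{prop_coll}(1) shows that any limit measure is supported on the cone points. If (a) failed, its mass would be at most $N\eta<\chi$. If $\mu_t(D_i)<\eta$, then $u(t+2)\to-\infty$ uniformly on $\overline{D_i}$ by Proposition \ref{prop_coll}(2), so (b) cannot fail either.

Take $E$ large in Lemma \ref{lem_test}. For $p_j\in Q$, let $Z_j$ be the set of $\tau$ whose solution satisfies $\mu_t(D_j)\ge\eta$ at all even times. It is closed, by continuous dependence. By (a), (b) and Lemma \ref{lem_test}, each $\tau$ lies in some $Z_j$ with $\tau_j>0$. The Knaster--Kuratowski--Mazurkiewicz lemma gives a point of $\bigcap_QZ_j$. The corresponding solution has the required masses.

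It remains to show that this solution is collapsing when $E$ is large. If not, then along a sequence $E\to\infty$ Proposition \ref{prop_conv} gives metrics with $K=1$ and $F\to-\infty$. They have $\mu(D_i)\ge\eta$ for $p_i\in Q$, and $\mu(D_i)\le\eta$ otherwise. By Proposition \ref{prop_coll}, along a subsequence their measures tend to $\sum_QM_j\delta_{p_j}$ with all $M_j>0$, and $u\to-\infty$ locally uniformly off $Q$. By \eqref{green}, in $D_j$ the function $v+\Lambda$ converges in $C^1_{loc}(D_j\setminus\{p_j\})$. The limit is $(a_j-M_j)s$ plus a harmonic function on $D_j$.

When $K=1$, the average of $v_s^2-v_\theta^2+e^{2v}$ over $\theta$ does not depend on $s$. Letting $s\to-\infty$ along a suitable sequence shows that it equals $a_j^2$. In the limit we get $(a_j-M_j)^2=a_j^2$, so $M_j=2a_j$. Then $\chi=2\sum_Qa_j$, which is a contradiction.
\end{proof}

For $\chi\ge2$ we use the compactness theorem for the singular Liouville equation \cite{BM,LS,BT,BaMo}. Let
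\[
\Gamma=\Big\{2l+2\sum_{i\in I}a_i:\ l=0,1,2,\dots,\ I\subset\{1,\dots,N\}\Big\} .
\]
The theorem states that, if $\chi>0$ and $\chi\notin\Gamma$, the functions $u$ for which $e^{2u}\tilde g$ has curvature $1$ are uniformly bounded.

\begin{thm}\label{thm_exist}
\begin{enumerate}
\item If $\chi<1+a_*$, then every nonempty set $Q$ of cone points with $2\sum_Qa_j<\chi$ occurs in Theorem \ref{thm_main}.
\item If $\chi>2a_*$, and either $\chi<2$ or $\chi\notin\Gamma$, then $(S,\beta)$ carries a collapsing solution.
\end{enumerate}
\end{thm}

\begin{proof}
Since $\eta<a_*$, statement (1) follows from Proposition \ref{prop_kkm} and Theorem \ref{thm_main}(1).

For (2), let $Q$ consist of one point with $a(q)=a_*$. If $\chi<2$, use Proposition \ref{prop_kkm}. If $\chi\notin\Gamma$, then $F$ is bounded below on the metrics of curvature $1$. By Lemma \ref{lem_test} there is an initial metric of lower energy. Its solution cannot converge in $H^1$ to such a metric, so it is collapsing by Proposition \ref{prop_conv}.
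\end{proof}

\begin{rem}
Let $S$ have genus $\gamma$, and take $a_1=a_2=\frac1{10}$ and $a_3=\frac32+2\gamma$. Then $\chi=\frac7{10}$. The limit of a collapsing solution is either $\Sigma(\frac1{10},\frac35)$ or a bouquet of two copies of $\Sigma(\frac1{10},\frac14)$, and both occur. So the limit depends on the initial metric, and it need not be a surface.
\end{rem}

\section{Solitons without rotational symmetry}\label{sec_nonsym}

The last section shows that Theorem \ref{thm_main} becomes false if $1+a_*$ is replaced by $1+a_*+\varepsilon$, for any $\varepsilon>0$.

The function $v(s+\hat ct,\theta)$ solves \eqref{cyl} exactly when
\begin{equation}\label{soliton}
v_{ss}+v_{\theta\theta}+e^{2v}(1-\hat c\,v_s)=0 .
\end{equation}
We look for solutions that bifurcate from the footballs.

Fix a small $\varepsilon>0$. Choose a path $(a,b)=(a(\tau),b(\tau))$, $0\le\tau\le1$, in $[1-\varepsilon,1+\varepsilon]^2$ from $(1-\varepsilon,1-\varepsilon)$ to $(1+\varepsilon,1+\varepsilon)$, with $a<b$ for $0<\tau<1$. Let $V$, $x$ and $c$ be the corresponding objects of Section \ref{sec_sol}, and let $K=1-cV'$. At $a=b=1$ we have $2Ke^{2V}=2\operatorname{sech}^2s$. By \eqref{phi} we may therefore assume that $2Ke^{2V}<4$ along the path.

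Let $X$ and $Y$ be the spaces of functions $\psi$ on the cylinder, even in $\theta$, with $\cosh(s/2)\psi$ in $C^{2,\alpha}$ and $C^\alpha$ respectively. Define $G_\tau:X\times\Real^2\to Y$ by letting $G_\tau(\psi,\lambda,\gamma)$ be the left side of \eqref{soliton} for
\[
v=V+\lambda+\psi,\qquad\hat c=c+\gamma .
\]
Then $G_\tau(0)=0$.

By separation of variables, the flat Laplacian $\triangle_0:X\to Y$ is injective, and its range consists of the functions orthogonal to $1$ and $s$. Choose $f_1(s),f_2(s)\in C_c^\infty$ spanning a complement of the range. Then $A(\psi,\lambda,\gamma)=\triangle_0\psi+\lambda f_1+\gamma f_2$ is an isomorphism. The map $G_\tau-A$ involves only first derivatives of $\psi$, with coefficients that decay faster than $e^{-\abs s}$. So $A^{-1}G_\tau$ is a compact perturbation of the identity, continuous in $\tau$.

\begin{lem}\label{lem_index}
The derivative $DG_\tau(0)$ is invertible on the $\theta$-independent part of $X\times\Real^2$ for every $\tau$. At $\tau=0$ and $\tau=1$ it is invertible on the whole space, and the Leray--Schauder indices of $A^{-1}G_0$ and $A^{-1}G_1$ at $0$ have opposite signs.
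\end{lem}

\begin{proof}
With $\xi=\lambda+\psi$, the derivative is $\mathcal L\xi-\gamma e^{2V}V'$, where
\[
\mathcal L\xi=e^{cx}\operatorname{div}(e^{-cx}\nabla\xi)+2Ke^{2V}\xi .
\]
Translation invariance gives $\mathcal LV'=0$. The operator $A^{-1}DG_\tau(0)$ splits into three blocks: the $\theta$-independent part, the mode $\cos\theta$, and the higher modes. The index is the product of their indices.

Suppose that $\xi=\xi(s)$ and $\mathcal L\xi=\gamma e^{2V}V'$. Multiplying by $e^{-cx}V'$ and integrating gives $\gamma=0$. Then $e^{-cx}(\xi'V'-\xi V'')$ is constant and tends to $0$, so $\xi$ is a multiple of $V'$. But $\xi$ has equal limits at $\pm\infty$ and $V'$ does not. Hence $\xi=0$, and the first block is invertible.

A decaying solution $\xi(s)\cos l\theta$ of $\mathcal L=0$ with $l\ge2$ vanishes by the maximum principle, since $2Ke^{2V}<l^2$. So the third block is invertible too. The indices of these two blocks do not depend on $\tau$.

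At the ends of the path, $a=b$, $c=0$ and $e^{2V}=a^2\operatorname{sech}^2(as)$. The second block is $I-T$, where
\[
T=(1-\partial_s^2)^{-1}\,2a^2\operatorname{sech}^2(as).
\]
This operator is symmetric on $H^1(\Real)$, and its eigenvalue equation is the P\"oschl--Teller equation. The eigenvalues are
\[
\frac2{(n+1/a)(n+1+1/a)},\qquad n=0,1,2,\dots
\]
They are simple, and the eigenfunctions decay like $e^{-\abs s}$. For $a<1$ all eigenvalues are less than $1$. For $a>1$ the first is greater than $1$ and the others are less than $1$. So the index of this block is $1$ at $\tau=0$ and $-1$ at $\tau=1$.
\end{proof}

\begin{thm}\label{thm_nonsym}
For every small $\varepsilon>0$ there are $a<b$ in $[1-\varepsilon,1+\varepsilon]$ and an admissible metric $g$ on the Riemann sphere, with angles $2\pi a$ at $0$ and $2\pi b$ at $\infty$, such that:
\begin{enumerate}
\item the solution starting from $g$ is the pullback of $g$ by $z\mapsto e^{\hat ct}z$, for some $\hat c>0$;
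\item the vector field $\hat c\,\partial_s$ is not a gradient, and $g$ has no circle of isometries.
\end{enumerate}
Here $\chi\le1+a_*+2\varepsilon$, and the conclusion of Theorem \ref{thm_main} fails for this solution.
\end{thm}

\begin{proof}
By Lemma \ref{lem_index} and the homotopy invariance of degree, there are nonzero zeros of $G_{\tau_n}$ that tend to $0$, with $\tau_n\to\tau_0\in(0,1)$. For large $n$ they depend on $\theta$, by the implicit function theorem in the $\theta$-independent class. They also have $\hat c>0$, since $c>0$ at $\tau_0$.

Take one of them and let $g=e^{2v}(ds^2+d\theta^2)$. By elliptic regularity all derivatives of $\psi$ decay exponentially, and the curvature of $g$ is $K_g=1-\hat cv_s$. So $g$ is admissible. Integrating \eqref{soliton} shows that its area is $2\pi(a+b)$, so $r=2$. Now (1) follows from uniqueness. The field $\xi=\hat c\,\partial_s$ is not a gradient, since $e^{2v}ds$ is not closed.

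Suppose that a vector field $Z$ generates a circle of isometries. Isometries are conformal, so $Z$ is a holomorphic field on the sphere. The Lie derivative of $g$ along $\xi$ is $2(1-K_g)g$, which is invariant under $Z$. So $[\xi,Z]$ is a Killing field. The curvature has the different limits $1-\hat ca$ and $1+\hat cb$ at the two tips, so the Killing fields form a space of dimension one.

Thus $Z$ is an eigenvector of $[\xi,\cdot]$, and hence a complex multiple of $\partial_z$, $z\partial_z$ or $z^2\partial_z$. Among these, only the rotation in $\theta$ generates a circle. This contradicts the dependence of $v$ on $\theta$.

Finally, $\chi=a+b$ and $a_*=\min\{1,a\}$, which gives the bound on $\chi$. All the metrics $g(t)$ are isometric to $g$. This metric does not have constant curvature. It is not isometric to a bouquet either, because a bouquet homeomorphic to the sphere is a single football, and a football has a circle of isometries.
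\end{proof}

\end{document}
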